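\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\YY}{\mathcal Y}
\newcommand{\WW}{\mathcal W}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\sE}{\mathsf E}
\newcommand{\sD}{\mathsf D}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\title[Optimal tails in random matching]{Optimal tails in random matching for general power costs}
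\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the length of the edges in the random matching problem with cost $|x-y|^p$, for every $p>1$ and in every dimension $d\ge3$. When the uniform measure on the torus is optimally transported to $n$ independent uniform points, a given point travels farther than $tn^{-1/d}$ with probability at most $Ce^{-ct^d}$. This decay is optimal, and it shows that the longest edge has order $(\log n/n)^{1/d}$. For bipartite matching, on the cube or on the torus, all moments of the edge lengths have the order of the interparticle distance. This proves for $p>1$ a conjecture of D'Achille, Mattesini and Trevisan, previously known on the torus up to logarithmic factors. The tail estimate rests on the strong concavity of the dual transport problem, which Mischler and Trevisan derived for power costs from the Pr\'ekopa--Leindler inequality, and which serves here as an ellipticity condition.
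\end{abstract}

\maketitle

\section{Introduction}

A matching of minimal total cost has no obvious reason to be good everywhere, since a few long edges hardly affect the total. Such edges matter, however. They govern the sensitivity of the cost to the sample, hence its concentration, and they determine the uniform error of empirical transport maps. In this paper we estimate how often they occur.

Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points in the cube $[0,1]^d$ or in the torus $\T^d=\R^d/\mathbb Z^d$, and write $|x-y|$ for the distance in both cases. For $p>1$, the \emph{matching to the reference measure} is the problem
\begin{equation}\label{eq:semi}
\min\Big\{\int|T(x)-x|^p\,dx\ :\ T_\sharp dx=\frac1n\sum_{i=1}^n\delta_{Y_i}\Big\},
\end{equation}
whose unique solution we call $T_n$. The \emph{bipartite matching} is the problem
\begin{equation}\label{eq:bip}
\mathcal C_n=\min_{\sigma}\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^p,
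\end{equation}
where $\sigma$ ranges over permutations. We call $\sigma_n$ a measurably chosen minimizer. If $d\ge3$, a typical edge has length of order $n^{-1/d}$ in both problems. Minimality, by itself, controls only the $p$-th moment of this length.

\subsection{Main results}

Our first result determines the tail of the displacement in \eqref{eq:semi}.

\begin{theo}\label{thm:tail}
Let $d\ge3$ and $p>1$, and consider \eqref{eq:semi} on $\T^d$. There are $c,C\in(0,\infty)$, depending only on $d$ and $p$, such that for all $n\ge1$, $x\in\T^d$ and $t\ge0$,
\begin{equation}\label{eq:tail}
\PP\big(|T_n(x)-x|>tn^{-1/d}\big)\le Ce^{-ct^d},
\end{equation}
and
\begin{equation}\label{eq:longest}
\PP\big(\|T_n-\mathrm{id}\|_{L^\infty}>tn^{-1/d}\big)\le Cne^{-ct^d}.
\end{equation}
\end{theo}

The second result gives moments instead of tails, but it allows two samples and a boundary.

\begin{theo}\label{thm:moments}
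Let $d\ge3$, $p>1$ and $q\in[1,\infty)$. There is $C=C(d,p,q)<\infty$ such that, on $[0,1]^d$ and on $\T^d$, for all $n\ge1$,
\begin{equation}
\EE\,\frac1n\sum_{i=1}^n|X_i-Y_{\sigma_n(i)}|^q+\EE\int|T_n(x)-x|^q\,dx\le Cn^{-q/d}.
\end{equation}
\end{theo}

\begin{rem}
Theorem \ref{thm:tail} is sharp up to the values of the constants. For $t\le cn^{1/d}$, the ball of radius $tn^{-1/d}$ around $x$ contains no $Y_i$ with probability at least $e^{-Ct^d}$, so no transport map has a better tail. Likewise, with probability tending to one, some ball of radius $c(\log n/n)^{1/d}$ is empty. Together with \eqref{eq:longest}, this gives
\[
c(\log n/n)^{1/d}\le\|T_n-\mathrm{id}\|_{L^\infty}\le C(\log n/n)^{1/d}
\]
with probability tending to one. Thus the optimal map for any $p>1$ also minimizes the longest edge, up to a constant factor.
\end{rem}

\begin{rem}
The gradient of $\mathcal C_n$ in $X_i$ has norm $p|X_i-Y_{\sigma_n(i)}|^{p-1}$ almost everywhere, and similarly in $Y_i$. As in \cite{DMT}, the Poincar\'e inequality therefore turns Theorem \ref{thm:moments} into a concentration bound: $\Var(n^{p/d-1}\mathcal C_n)\le Cn^{2/d-1}$ for all $p>1$ and $d\ge3$.
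\end{rem}

\subsection{Related literature}

Matchings with short edges have long been known to exist. After the work of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, Shor and Yukich \cite{SY} showed that the smallest possible longest edge has order $(\log n/n)^{1/d}$ for $d\ge3$. Mark\'o and Tim\'ar \cite{MaTi} built an allocation of the Lebesgue measure to a Poisson process with tail $e^{-ct^d}$. These results do not describe the minimizers of \eqref{eq:semi} or \eqref{eq:bip}.

For $p=2$, the minimizers can be studied by linearizing the Monge--Amp\`ere equation. This gives a regularity theory above a random scale with stretched exponential moments \cite{GHO,GH}. For the fluctuations of the quadratic cost, see \cite{FM,Feng}.

For general $p$, D'Achille, Mattesini and Trevisan \cite{DMT} conjectured that all moments of the edge lengths in \eqref{eq:bip} have the order of the interparticle distance. The work closest to ours is that of Goldman, Koch and Trevisan \cite{GKT}, who prove this on the torus up to logarithmic factors, and deduce concentration for $p\ge2$. Theorem \ref{thm:moments} removes the logarithms and includes the cube. We know of no earlier proof of the optimal decay \eqref{eq:tail}.

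The main tool for Theorem \ref{thm:tail} comes from the stability theory of optimal transport. The following result extends the quadratic case, due to Delalande and M\'erigot \cite{DM}.

\begin{theo}[Mischler and Trevisan \cite{MT}]\label{thm:MT}
Let $p\ge2$, let $\rho$ be a $\log$-concave probability density with bounded support, and let $\mu_0,\mu_1$ be probability measures on a compact set $\YY$. If $(\phi_k,\psi_k)$ are Kantorovich potentials between $\rho$ and $\mu_k$, then
\[
\Var_\rho(\phi_1-\phi_0)\le C(p,\rho,\YY)\int(\psi_1-\psi_0)\,d(\mu_1-\mu_0).
\]
For $1<p<2$ the same holds with the integral raised to the power $2(p-1)/p$.
\end{theo}

A localized quadratic version of this inequality was applied to random matching in \cite{HGT}, to prove convergence of the expected cost.

\subsection{Comments on the proof technique}

The established way to bound the displacement is to compare the potential, at each scale, with the solution of an equation of $p$-Laplace type. We use this comparison in the form proved by Koch \cite{Koch}. Its error is as large as the microscopic displacement and does not decay with the scale. For the tail at level $t$ we can therefore afford it only between the scales $t$ and $t^C$, in units of $n^{-1/d}$.

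At larger scales we compare the potential with another Kantorovich potential. The argument behind Theorem \ref{thm:MT}, applied on microscopic balls, controls the difference of two potentials with no error term. As a result, the difference obeys De Giorgi's estimates whenever the two samples nearly coincide. Next, concentration of measure shows that any coarse shape of the potential which is not very unlikely, and any translate of that shape, occur for two samples that nearly coincide. De Giorgi's estimates thus apply to difference quotients, and they give a Lipschitz bound at large scales. Such bounds are familiar in stochastic homogenization \cite{AS}, but here no homogenized equation has to be identified.

Theorem \ref{thm:moments} does not use strong concavity. It follows from Koch's theorem by the level set method of Caffarelli and Peral \cite{CP}, applied to a maximal function that ignores the scales at which linearization is invalid.

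\subsection{Extensions and open problems}

The following cases are not covered here.
\begin{enumerate}
\item We do not prove \eqref{eq:tail} for the bipartite problem. When both measures are discrete, the dual functional is piecewise linear and strong concavity fails.
\item The proof of Theorem \ref{thm:tail} uses translation invariance. Boundaries and non-uniform densities would require a further argument.
\item Both proofs use strict convexity of the cost, which excludes $p=1$.
\end{enumerate}

\subsection{Structure of the paper}

Section \ref{sec:basic} fixes the notation and collects preliminary estimates. Theorem \ref{thm:tail} is proved in Section \ref{sec:tail} and Theorem \ref{thm:moments} in Section \ref{sec:moments}. These two sections are independent of each other.

\section{Notation and basic facts}\label{sec:basic}

\subsection{General notation}

We fix $d\ge3$ and $p>1$. Unless stated otherwise, constants depend only on $d$ and $p$. We write $B_R(z)$ for Euclidean balls, $B_R=B_R(0)$, $|A|$ for the Lebesgue measure of $A$, and $\WW_p$ for the Wasserstein distance between measures of equal mass. We set
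\[
\|f\|_{q,R}=\Big(\frac1{|B_R|}\int_{B_R}|f|^q\Big)^{1/q},\qquad \Delta_ef(x)=f(x+e)-f(x),\qquad \osc_Af=\sup_Af-\inf_Af.
\]
Let $m$ be a measure and $Q$ a ball of radius $R$ or a cube of side $R$. With $\kappa=m(Q)/|Q|$, define
\[
\sD_m(Q)=\frac1{|Q|}\WW_p^p\big(m|_Q,\kappa\,dx|_Q\big)+R^p\frac{|\kappa-1|^p}{\kappa^{p-1}}\in[0,\infty].
\]
If $C_1$ is a large enough constant, then
\begin{equation}\label{eq:kappa}
\sD_m(Q)\le(R/C_1)^p\quad\Longrightarrow\quad 1/2\le\kappa\le2.
\end{equation}

\subsection{Periodic plans and potentials}

We dilate space by $L=n^{1/d}$ and give each point unit mass. We then extend the optimal plan to a measure $\pi$ on $\R^d\times\R^d$. On the torus we lift each pair to a shortest segment and take all its translates by $L\mathbb Z^d$. On the cube we take all images under the group generated by the reflections in the faces, so that the period is $2L$. The marginals of $\pi$ are called $\rho$ and $\mu$. Each is either the Lebesgue measure or an \emph{extended sample}, that is, the counting measure of all images of $n$ independent uniform points.

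The projection onto the torus and the folding map onto the cube are $1$-Lipschitz. Composing Kantorovich potentials with them gives periodic functions with
\begin{equation}\label{eq:dual}
\phi(x)+\psi(y)\le|x-y|^p,\qquad\text{with equality on }\supp\pi.
\end{equation}
Hence the restriction of $\pi$ to any bounded set is optimal between its marginals. We define
\begin{gather*}
\fe(A)=\int\big(1_A(x)+1_A(y)\big)|x-y|^p\,d\pi,\\
\sE(z,R)=\frac{\fe(B_R(z))}{|B_R|},\qquad \sD(z,R)=\sD_\rho(B_R(z))+\sD_\mu(B_R(z)),\\
\ell(z)=\sup\big\{|x-y|:(x,y)\in\supp\pi,\ x\in B_1(z)\text{ or }y\in B_1(z)\big\},
\end{gather*}
with $\sup\emptyset=0$. Note that $\ell\le\sqrt dL$.

When $\rho$ is the Lebesgue measure, $\phi(x)=\min_{y\in\supp\mu}\{|x-y|^p-\psi(y)\}$. For almost every $x$ the minimum is attained at a single atom $T(x)$, and
\begin{equation}\label{eq:grad}
|\nabla\phi(x)|=p|T(x)-x|^{p-1}.
\end{equation}
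We discard the null event that two sample points coincide, so each cell $T^{-1}(y)$ has volume one. The sample determines $T$, and therefore determines $\phi$ up to a constant.

\subsection{Linearization}

We quote the main theorem of \cite{Koch} for the cost $|x-y|^p$, after rescaling, and keep only the conclusions that we need.

\begin{theo}[Koch]\label{thm:koch}
For every $\tau>0$ there are $\eps_\tau>0$ and $C_\tau<\infty$ with the following property. Let $\pi$ be an optimal plan between compactly supported measures $\rho,\mu$ on $\R^d$, and set
\[
E=\frac1{|B_R|}\int_{(B_R\times\R^d)\cup(\R^d\times B_R)}|x-y|^p\,d\pi,\qquad D=\sD_\rho(B_R)+\sD_\mu(B_R).
\]
If $E+D\le\eps_\tau R^p$, there is a vector field $V$ on $B_{R/4}$ such that
\[
\int_{B_{R/4}\times\R^d}|y-x-V(x)|^p\,d\pi\le(\tau E+C_\tau D)|B_R|,\qquad \sup_{B_{R/4}}|V|^p\le C(d,p)(E+D).
\]
\end{theo}

For our periodic plans we use it in the following form.

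\begin{lem}\label{lem:lin}
There is $C_0\ge1$ such that, for every $\tau\in(0,1)$ and for some $\delta=\delta(\tau)\in(0,1/C_1)$, the following holds. Suppose that
\[
0<\lambda\le\delta R,\qquad \sE(z,R)\le\lambda^p,\qquad \sD(z,R)\le(\delta\lambda)^p.
\]
Then:
\begin{enumerate}
\item every pair in $\supp\pi$ with an endpoint in $B_{R/2}(z)$ has length at most $R/8$;
\item $\fe\le C_0\lambda^p(\rho+\mu)+\fr$ on $B_{R/8}(z)$, for a measure $\fr\ge0$ of mass at most $\tau\lambda^p|B_R|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By symmetry, suppose that $(x,y)\in\supp\pi$, $x\in B_{R/2}(z)$ and $l=|x-y|>R/8$. Let $\bar x$ be the point of the segment $[x,y]$ at distance $R/16$ from $x$, and fix a small $\eta>0$. If $\delta$ is small in terms of $\eta$, the bound on $\sD$ gives $\rho(B_{\eta R}(\bar x))\ge c(\eta R)^d$. The bound on $\sE$ then provides $(x',y')\in\supp\pi$ with $|x'-\bar x|\le\eta R$ and $|x'-y'|\le\eta R$. By \eqref{eq:dual},
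\[
l^p\le|x-y'|^p+|x'-y|^p\le(R/16+2\eta R)^p+(l-R/16+\eta R)^p.
\]
Since $l^p-(l-R/16+\eta R)^p$ increases with $l$, we obtain $8^{-p}\le2(1/16+2\eta)^p$. This is false for small $\eta$, because $p>1$.

(2) Apply Theorem \ref{thm:koch}, with $2^{-p-1}\tau$ in place of $\tau$, to the pairs with an endpoint in $B_R(z)$. Let $\fr$ be the sum of the two marginals of $2^{p-1}|y-x-V(x)|^p1_{B_{R/4}(z)}(x)\,\pi$. Its mass is as claimed if $\delta$ is small. By (1), a pair with an endpoint in $B_{R/8}(z)$ has $x\in B_{R/4}(z)$. For such a pair, $|y-x|^p\le2^{p-1}\big(|V(x)|^p+|y-x-V(x)|^p\big)$.
\end{proof}

\subsection{Two probabilistic estimates}

The first estimate bounds $\sD$. It combines a dyadic decomposition, as in \cite{AKT}, with the comparison between $\WW_p$ and a negative Sobolev norm from \cite{Le}.

\begin{lem}\label{lem:data}
If the constants $s_0$ and $C_1$ are large enough, the following holds. Let $m$ be an extended sample. Let $Q$ be a ball of radius $R\le L$, or the cube $[0,L]^d$ with $R=L$. Then, for $s_0\le s\le R/C_1$,
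\[
\PP\big(\sD_m(Q)>\tfrac12s^p\big)\le C\exp\big(-cs^d(R/s)^{1/(2p)}\big).
\]
\end{lem}

\begin{proof}
It suffices to prove this with the threshold $(Cs)^p$. A ball is the image of a cube under a volume preserving bi-Lipschitz map \cite{GHKR}. So we may assume that $Q$ is a cube of side $R$, provided that we use only the following property of $m$. If $|h|\le1$ and $h$ vanishes outside $A\subseteq Q$, then $\int h\,dm$ is a sum of independent variables bounded by $C$, and it has mean $\int h\,dx$ and variance at most $C|A|$.

For $r=2^{-j}R\ge s$, divide $Q$ into $N=(R/r)^d$ cubes $Q'$. Set $\xi_{Q'}=m(Q')/r^d-1$ and $a=(s/r)^{5/4}\le1$. Suppose that the $k$-th largest of the $|\xi_{Q'}|$ exceeds $x_k=a(N/k)^{1/(2p)}$. Then some signed sum of $k$ of them exceeds $kx_k$. By Bernstein's inequality, this has probability at most
\[
(2eN/k)^k\exp\big(-ckr^d\min(x_k,x_k^2)\big)\le\exp\big(-c's^d(r/s)^{1/2}k(N/k)^{1/(2p)}\big).
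\]
Here we used $r^da^2\ge s^d(r/s)^{1/2}$, and $s\ge s_0$ to absorb the first factor. We sum over $k$ and $r$. Outside an event of the claimed probability we find, for every $r$,
\begin{equation}\label{eq:xi}
\frac1N\sum_{Q'}|\xi_{Q'}|^p\le\frac{a^p}N\sum_{k=1}^N(N/k)^{1/2}\le2(s/r)^{5p/4}.
\end{equation}
For $r=R$ this gives $R|\kappa-1|\le2s$, so $1/2\le\kappa\le2$.

Let $m_r$ be the density equal to $1+\xi_{Q'}$ on each $Q'$. In each cube of side $2r$, the function $m_r-m_{2r}$ is the divergence of a field with zero normal component, bounded by $Cr$ times the largest $|\xi_{Q'}|$ in that cube. By \eqref{eq:xi}, the resulting field on $Q$ has $L^p$ norm at most $Cs(s/r)^{1/4}|Q|^{1/p}$. Let $r_0\in[s,2s)$ be the last scale. Summing the fields gives $m_{r_0}-\kappa=\operatorname{div}\Xi$, with $\|\Xi\|_{L^p}^p\le Cs^p|Q|$. The Benamou--Brenier formula, along the path $(1-t^p)m_{r_0}+t^p\kappa$, yields $\WW_p^p(m_{r_0},\kappa)\le p^p\kappa^{1-p}\|\Xi\|^p_{L^p}$. Finally, $\WW_p^p(m|_Q,m_{r_0})\le Cs^p|Q|$.
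\end{proof}

The second estimate is a form of the blowing-up lemma, see \cite{Mar}.

\begin{lem}\label{lem:blow}
Consider $n$ independent uniform points on the torus of volume $n$. Let $A$ be a Borel subset of the torus, let $H\ge1$, and let $\mathcal A_0,\mathcal A_1$ be sets of configurations, each of probability at least $e^{-H}$. Then there are $\mu_0\in\mathcal A_0$ and $\mu_1\in\mathcal A_1$ with
\[
|\mu_0-\mu_1|(A)\le C\big(\sqrt{H|A|}+H\big).
\]
\end{lem}

\begin{proof}
The function $F(\mu)=\inf_{\mu_0\in\mathcal A_0}|\mu-\mu_0|(A)$ is universally measurable. Replacing a point $Y_i$ by $Y_i'$ changes it by at most $1_A(Y_i)+1_A(Y_i')$. Its Doob martingale therefore has increments bounded by $2$, with conditional variances at most $4|A|/n$. By Bernstein's inequality for martingales \cite{Fr}, $\PP(|F-\EE F|\ge x)<e^{-H}$ for $x=C(\sqrt{H|A|}+H)$. So both $\mathcal A_0$ and $\mathcal A_1$ meet $\{|F-\EE F|<x\}$. Since $F=0$ on $\mathcal A_0$, we have $F<2x$ somewhere on $\mathcal A_1$.
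\end{proof}

\section{Optimal tails of the displacement}\label{sec:tail}

In this section we work on the torus, and $\rho$ is the Lebesgue measure. We fix the exponents
\[
\alpha=\frac1{8d},\qquad\beta=\frac1{200d},\qquad\gamma=\beta^2.
\]
We say that $\mu$ is \emph{$b$-regular} on a set if $\ell(z)\le b$ and $\mu(B_2(z))\le b$ at every point $z$ of that set. The main estimate is the following Lipschitz bound at large scales.

\begin{theo}\label{thm:lip}
For every small enough $\eps>0$ there is $R_\eps$ such that, if $R_\eps\le R\le L^{1+2\beta}$, the following holds outside an event of probability $\exp(-R^{1/4})$. If $\mu$ is $R^\eps$-regular on $B_{10R}$, then
\begin{equation}\label{eq:lip}
|\phi(e)-\phi(0)|\le R^{2\gamma}\Big(\frac{|e|}R\osc_{B_{10R}}\phi+R^{1-\alpha}\Big)\qquad\text{for all }|e|\le R.
\end{equation}
\end{theo}

We first show that it implies the main result.

\begin{proof}[Proof of Theorem \ref{thm:tail}]
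By translation invariance, $P(t)=\PP(\ell(z)>t)$ does not depend on $z$. We shall find $c>0$ and $t_0$ such that, for $t\ge t_0$,
\begin{equation}\label{eq:induction}
P(s)\le e^{-s}\ \text{ for all }s\ge2t\quad\Longrightarrow\quad P(t)\le e^{-ct^d}.
\end{equation}
We may take $ct_0^{d-1}\ge1$. Since $P(s)=0$ for $s\ge\sqrt dL$, a descending induction then gives $P(t)\le e^{-ct^d}$ for all $t\ge t_0$. This proves \eqref{eq:tail}, and \eqref{eq:longest} follows by covering the torus with $Cn$ unit balls.

Assume the left-hand side of \eqref{eq:induction}, with $t$ large and $L\ge t/\sqrt d$. Fix a small $\eps$ and set $A=2d/\eps$.

\emph{Large scales.} Suppose first that $L>t^{3A}$. Let $R_0=L^{1+2\beta}$ and $R_{j+1}=R_j^{1-\alpha/2}$. Let $R_*$ be the last of these radii that is at least $t^A$, so that $R_*\le t^{2A}$. For $R\ge t^A$ we have $R^\eps\ge t^{2d}$. Our assumption and the binomial tail bound show that $\mu$ fails to be $R^\eps$-regular on $B_{10R}$ with probability at most $CR^de^{-cR^\eps}$. Hence, outside an event of probability $e^{-t^d}$, both regularity and \eqref{eq:lip} hold for all $R=R_j\ge R_*$.

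We claim that, for all these radii,
\begin{equation}\label{eq:flat}
\osc_{B_{10R}}\phi\le R^{1-\beta}.
\end{equation}
For $R=R_0$, periodicity and \eqref{eq:grad} give $\osc\phi\le CLR_0^{p\eps}$. This suffices for small $\eps$, because $1/(1+2\beta)<1-\beta$. If \eqref{eq:flat} holds for $R=R_j$, then \eqref{eq:lip} gives
\[
\osc_{B_{10R_{j+1}}}\phi\le2R^{2\gamma}\big(10R^{1-\beta-\alpha/2}+R^{1-\alpha}\big)\le R_{j+1}^{1-\beta},
\]
because $\beta\le\alpha/2$ and $2\gamma<\alpha\beta/2$. The claim follows.

Now take $R=R_*$, $B=B_{2R}$ and $\kappa=\mu(B)/|B|$, and normalize $\phi(0)=0$. On $B_{3R}$, both $|\phi|$ and the values of $|\psi|$ at atoms are at most $2R^{1-\beta}$. The measures $T_\sharp(dx|_B)$ and $\mu|_B$ differ by at most $CR^{d-1+\eps}$ in total variation, and the same bound holds for $|\kappa-1||B|$. By \eqref{eq:dual},
\begin{align*}
\int_B|T(x)-x|^p\,dx=\int_B(\phi+\psi\circ T)&\le\kappa\int_B\phi+\int_B\psi\,d\mu+CR^{d-\beta+\eps}\\
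&\le|B|\big(\sD_\mu(B)+1\big).
\end{align*}
With $Q_*=B_{2R_*}$ we conclude that
\begin{equation}\label{eq:start}
\sE(0,R_*)\le C\big(\sD_\mu(Q_*)+1\big).
\end{equation}
If instead $L\le t^{3A}$, we set $R_*=L$ and $Q_*=[0,L]^d$, and \eqref{eq:start} holds by optimality. In both cases $R_*$ is deterministic and $t/\sqrt d\le R_*\le t^{3A}$.

\emph{Small scales.} Let $\eta=\min\{1/(6A),1/(4pd)\}$. Choose $\theta\le\min\{1/8,1/\sqrt d\}$ with $\theta^{-\eta p}\ge3C_0+1$. Let $\delta$ be given by Lemma \ref{lem:lin} for $\tau=\theta^d$, and set
\[
\lambda(R)=\delta\theta^2\,t\,(t/R)^\eta.
\]
For $\theta t\le R\le R_*$ we have $c\sqrt t\le\lambda(R)\le\delta R$. Fix a small constant $\delta'\le\delta$. For $s=\delta'\lambda(R)$, the exponent in Lemma \ref{lem:data} satisfies $s^d(R/s)^{1/(2p)}\ge ct^d(R/t)^{1/(4p)}$. So, outside an event of probability $Ce^{-ct^d}$,
\[
\sD_\mu(Q_*)\le(\delta'\lambda(R_*))^p,\qquad\sD(0,R)\le(\delta'\lambda(R))^p\quad\text{for all }R=\theta^jR_*\ge\theta t,\ j\ge0.
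\]
By \eqref{eq:start}, the inequality $\sE(0,R)\le\lambda(R)^p$ holds for $R=R_*$. If it holds for some $R=\theta^jR_*>t$, then Lemma \ref{lem:lin}(2) and \eqref{eq:kappa} give
\[
\sE(0,\theta R)\le(3C_0+1)\lambda(R)^p\le\lambda(\theta R)^p.
\]
Thus it holds for one of these radii $R\in[\theta t,t]$, and Lemma \ref{lem:lin}(1) yields $\ell(0)\le t$. We have shown that $P(t)\le e^{-t^d}+Ce^{-ct^d}$, with constants depending only on $d$ and $p$. This gives \eqref{eq:induction} with a smaller $c$.
\end{proof}

It remains to prove Theorem \ref{thm:lip}. We proceed in three steps, one in each subsection.
\begin{enumerate}
\item[\emph{Step 1.}] We prove strong concavity on a unit ball, with a constant polynomial in the regularity parameter.
\item[\emph{Step 2.}] We deduce elliptic estimates for the difference between the potentials of two samples that nearly coincide.
\item[\emph{Step 3.}] We transfer these estimates to the difference quotients of a single potential.
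\end{enumerate}

\subsection{Local strong concavity}

The proof of the next lemma is the argument of \cite{MT}: regularize the minimum, use $\log$-concavity of the partition function, and take the temperature equal to the oscillation. One point differs. For $p<2$ the cost is singular only at finitely many target points, and compensating each singularity separately keeps the inequality quadratic.

\begin{lem}\label{lem:concave}
Let $b\ge1$ and $B=B_1(z)$. Let $\YY\subseteq B_{2b}(z)$ be finite, with at most $2b$ points in $B_2(z)$. Given $\psi,f:\YY\to\R$, set
\[
\varphi_t(x)=\min_{y\in\YY}\{|x-y|^p-\psi(y)-tf(y)\}.
\]
Let $S_0,S_1:B\to\YY$ be measurable maps that attain this minimum almost everywhere, for $t=0$ and $t=1$ respectively. Then
\begin{equation}\label{eq:concave}
\min_{a\in\R}\int_B|\varphi_0-\varphi_1-a|^2\le Cb^p\int_B(f\circ S_1-f\circ S_0).
\end{equation}
\end{lem}

\begin{proof}
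For $p\ge2$ let $g(x)=Cb^{p-2}|x-z|^2$. For $p<2$ let
\[
g(x)=|x-z|^2+\sum_{y\in\YY\cap B_2(z)}|x-y|^p.
\]
In both cases, for every $y\in\YY$, the function $g(x)-|x-y|^p$ is convex on $B$, with oscillation at most $M=Cb^p$. For $\varsigma>0$ define
\[
\Phi_t(x)=\varsigma\log\sum_{y\in\YY}\exp\Big(\frac{g(x)-|x-y|^p+\psi(y)+tf(y)}\varsigma\Big).
\]
This function is jointly convex in $(t,x)$ and smooth in $t$, and $\osc_B\Phi_t\le M$. It converges uniformly to $g-\varphi_t$ as $\varsigma\to0$.

By the Pr\'ekopa--Leindler inequality \cite{Pr}, $t\mapsto\log\int_Be^{-\Phi_t/M}$ is concave. Differentiating twice in $t$ gives
\[
\min_a\int_B|\dot\Phi_t-a|^2e^{-\Phi_t/M}\le M\int_B\ddot\Phi_t\,e^{-\Phi_t/M}.
\]
The weight varies on $B$ by a factor less than $3$, and $\ddot\Phi_t\ge0$. We may therefore remove it, at the cost of this factor. Integrating over $[t_0,t_1]\subset(0,1)$ and using Jensen's inequality, we get
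\[
\min_a\int_B|\Phi_{t_1}-\Phi_{t_0}-a|^2\le3M\int_B(\dot\Phi_{t_1}-\dot\Phi_{t_0})\le3M\int_B\Big(\frac{\Phi_1-\Phi_{t_1}}{1-t_1}-\frac{\Phi_{t_0}-\Phi_0}{t_0}\Big).
\]
Let $\varsigma\to0$. Since $\varphi_{t_1}-\varphi_1\le(1-t_1)f\circ S_1$ and $\varphi_0-\varphi_{t_0}\ge t_0f\circ S_0$, the limit of the last integrand is at most $f\circ S_1-f\circ S_0$. We conclude by letting $t_0\to0$ and $t_1\to1$.
\end{proof}

\subsection{The difference of two potentials}

From now on $b=R^\eps$. The letter $\Lambda$ denotes a quantity of the form $Cb^C$, where $C=C(d,p)$ may change from line to line. If $\eps$ is small and $R$ is large, $\Lambda$ is smaller than any given positive power of $R$.

\begin{prop}\label{prop:elliptic}
Let $\eps$ be small and $R$ large. Let $\mu_0,\mu_1$ be configurations that are $b$-regular on $B_{5R}$, with potentials $\phi_0,\phi_1$, and let $u=\phi_0-\phi_1$. Assume that
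\begin{equation}\label{eq:close}
|\mu_0-\mu_1|(B_{5R})\le R^{d/2+1/7},\qquad\sup_{B_{5R}}|u|\le R^{1.01}.
\end{equation}
Then, for all $|e|\le R$,
\begin{align}
\|\Delta_eu\|_{2,R}&\le\Lambda\Big(\frac{|e|}R\|u\|_{2,4R}+R^{5/6}\Big),\label{eq:H1}\\
|u(0)|&\le R^\gamma\|u\|_{2,R}+R^{1-\alpha}.\label{eq:sup}
\end{align}
\end{prop}

\begin{proof}
Let $T_0,T_1$ be the optimal maps. By \eqref{eq:grad}, $\phi_0$ and $\phi_1$ are $\Lambda$-Lipschitz on $B_{5R}$. We need both dual potentials at the atoms of both measures, so we set
\[
\psi_k(y)=\inf_{x\in B_{5R}}\{|x-y|^p-\phi_k(x)\},\qquad v=\psi_1-\psi_0.
\]
For almost every $x\in B_{5R}$ we then have $\phi_k(x)+\psi_k(y)\le|x-y|^p$ for all $y$, with equality at $y=T_k(x)$. Consequently
\begin{equation}\label{eq:order}
v\circ T_0\le u\le v\circ T_1\qquad\text{a.e. on }B_{5R}.
\end{equation}
Since $p>1$, the Lipschitz bound gives $-\Lambda\le\phi_k+\psi_k\le0$ on $B_{5R}$. Hence $|v-u|\le\Lambda$ there.

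Fix $a\ge0$ and let $w=(u-a)_+$ and $f=(v-a)_+$. Let $\bar w$ be the convolution of $w$ with a fixed smooth probability density supported in $B_1$, so that $|w-\bar w|\le\Lambda$ on $B_{4R}$. Let $J=\lceil2d/\gamma\rceil$. We shall prove the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
R\,\|\nabla\bar w\|_{2,r'}\le\Lambda\big(\|w\|_{2,r}+R^{5/6}\big)
\end{equation}
for $R/2\le r'<r\le4R$ with $r-r'\ge R/(2J)$.

\emph{Lower ellipticity.} For $z\in B_{4R}$, apply Lemma \ref{lem:concave} to $\psi_0$ and $f$, with $\YY$ the set of atoms of $\mu_0+\mu_1$ in $B_{2b}(z)$. Since $\psi_0+f=\max(\psi_0,\psi_1-a)$, we have
\[
\varphi_0=\phi_0,\qquad\varphi_1=\min(\phi_0,\phi_1+a)=\phi_0-w\qquad\text{on }B_1(z).
\]
We may take $S_0=T_0$ and $S_1(x)\in\{T_0(x),T_1(x)\}$. By \eqref{eq:order}, $f\circ S_1\le f\circ T_1$. Therefore
\begin{equation}\label{eq:lower}
|\nabla\bar w(z)|^2\le C\min_{a'\in\R}\int_{B_1(z)}|w-a'|^2\le\Lambda\int_{B_1(z)}(f\circ T_1-f\circ T_0).
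\end{equation}

\emph{Upper ellipticity.} For atoms $y,y'\in B_{4R}$ let $m_{yy'}=|\{T_0=y,\ T_1=y'\}|\le1$. If $m_{yy'}>0$, then $|y-y'|\le2b$ and $v(y')\ge v(y)$. We claim that in this case
\begin{equation}\label{eq:upper}
m_{yy'}\le\Lambda\big(v(y')-v(y)\big)\qquad\text{provided that }|y-y'|>1/(4b).
\end{equation}
Indeed, let $G(x)=|x-y|^p-|x-y'|^p$. On the set $\{T_0=y,\ T_1=y'\}$, optimality gives
\[
\psi_1(y)-\psi_1(y')\le G\le\psi_0(y)-\psi_0(y').
\]
This interval has length $v(y')-v(y)$, and the set lies within distance $b$ of $y$. For $|x-y|\le b$, the standard monotonicity inequality for the gradient of $|\cdot|^p$ gives
\[
\nabla G(x)\cdot\frac{y'-y}{|y'-y|}\ge c\,\big(|x-y|+|x-y'|\big)^{p-2}|y-y'|\ge\frac1\Lambda.
\]
Now \eqref{eq:upper} follows by Fubini's theorem, along lines parallel to $y'-y$.

\emph{Proof of \eqref{eq:cacc}.} Join two atoms of $\mu_0+\mu_1$ when their distance is at most $1/(4b)$. A ball of radius $2$ centred in $B_{5R}$ contains at most $2b$ atoms. So every connected component that meets $B_{4R}$ has diameter at most $1$.

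Take a $C/R$-Lipschitz function with values in $[0,1]$, equal to $1$ on $B_{r'+3b}$ and to $0$ outside $B_{r-5b}$. On each component, let $\chi$ be the value of this function at one chosen atom. Then $\chi\circ T_1=1$ on $B_{r'+1}$. Moreover, if $m_{yy'}>0$ and $\chi(y)\ne\chi(y')$, then \eqref{eq:upper} applies, $|\chi(y)-\chi(y')|\le\Lambda/R$, and $T_0^{-1}(y)\subseteq B_r$.

In the following sums over pairs $(y,y')$, write $m=m_{yy'}$ and use a prime for evaluation at $y'$. Let
\[
S=\int(\chi^2\circ T_1)(f\circ T_1-f\circ T_0)=\sum m\chi'^2(f'-f).
\]
All its terms are nonnegative. Since $T_k$ maps the Lebesgue measure to $\mu_k$,
\begin{equation}\label{eq:S}
S=\int\chi^2f\,d(\mu_1-\mu_0)+\sum mf\big(2\chi'(\chi-\chi')+(\chi-\chi')^2\big).
\end{equation}
By \eqref{eq:close}, the integral is at most $2R^{d/2+1/7+1.01}\le R^{d-1/3}$, because $d\ge3$. In a nonzero term of the last sum we have $f>0$, hence $f'-f=v'-v$. Thus \eqref{eq:upper} and Young's inequality give
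\[
2mf\chi'|\chi-\chi'|\le\tfrac12m\chi'^2(f'-f)+\Lambda R^{-2}f^2,\qquad mf(\chi-\chi')^2\le\Lambda R^{-2}(1+f^2).
\]
Each $y$ occurs in at most $\Lambda$ such terms. By \eqref{eq:order}, $f(y)\le w$ on the cell $T_0^{-1}(y)$, which has volume one. So \eqref{eq:S} yields
\[
\tfrac12S\le R^{d-1/3}+\Lambda R^{-2}\int_{B_r}(1+w^2).
\]
Integrating \eqref{eq:lower} gives $\int_{B_{r'}}|\nabla\bar w|^2\le\Lambda S$, and \eqref{eq:cacc} follows.

\emph{Proof of \eqref{eq:H1}.} The hypotheses are symmetric in $\mu_0$ and $\mu_1$, so \eqref{eq:cacc} also holds for $-u$. Take $a=0$, $r'=2R$ and $r=4R$. For $w=u_+$ and $w=u_-$, use $\|\Delta_ew\|_{2,R}\le C|e|\,\|\nabla\bar w\|_{2,2R}+\Lambda$.

\emph{Proof of \eqref{eq:sup}.} We perform $J$ steps of De Giorgi's iteration. By \eqref{eq:cacc} and the Sobolev inequality,
\begin{equation}\label{eq:sob}
\|w\|_{2d/(d-2),\,r'}\le\Lambda\big(\|w\|_{2,r}+R^{5/6}\big).
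\end{equation}
For $0\le j\le J$ set
\[
h=R^{\gamma/2}\big(\|u\|_{2,R}+R^{5/6}\big),\qquad r_j=R\Big(1-\frac j{2J}\Big),\qquad N_j=\|(u-jh)_+\|_{2,r_j}.
\]
Note that $N_j\le C\|u\|_{2,R}$. By Chebyshev's inequality, $\{u>(j+1)h\}$ occupies a fraction at most $C(N_j/h)^2\le CR^{-\gamma}$ of $B_{r_{j+1}}$. H\"older's inequality and \eqref{eq:sob}, with $a=jh$, give
\[
N_{j+1}\le\Lambda R^{-\gamma/d}(N_j+R^{5/6})\le\tfrac12R^{-\gamma/(2d)}(N_j+R^{5/6}).
\]
Hence $N_J\le N_0/R+R^{5/6}\le2R^{5/6}$.

Suppose that $s=u(0)-Jh$ is positive. Then $u-Jh\ge s/2$ on the ball of radius $\min(s/\Lambda,R/2)$ around the origin. The bound on $N_J$ forces either $s\le CR^{5/6}$ or $s^{d+2}\le\Lambda R^{d+5/3}$. Since $\alpha<1/(3d+6)$, in both cases $s\le R^{1-\alpha}/2$. Also $Jh\le R^\gamma\|u\|_{2,R}+R^{1-\alpha}/2$. This bounds $u(0)$ from above, and the lower bound follows by symmetry.
\end{proof}

\subsection{Difference quotients}

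\begin{proof}[Proof of Theorem \ref{thm:lip}]
Let $r=R^{1-\alpha}$, and normalize potentials to vanish at the origin. If $\mu$ is $b$-regular on $B_{10R}$, its potential is $\Lambda$-Lipschitz on this ball. Round its values to multiples of $r/4$ on a net of mesh $r/(8\Lambda)$. This partitions the regular configurations into at most
\[
\exp\big(\Lambda(R/r)^d\log R\big)=\exp\big(\Lambda R^{1/8}\log R\big)\le\exp(R^{1/4})
\]
classes, in each of which any two potentials differ by at most $r$ on $B_{10R}$. We discard the classes of probability less than $\exp(-2R^{1/4})$. Their union has probability at most $\exp(-R^{1/4})$.

Let $\phi$ be the potential of any configuration in a remaining class $\mathcal A$, and let $|e|\le R$. The set obtained by translating every configuration of $\mathcal A$ by $-e$ has the same probability as $\mathcal A$. Apply Lemma \ref{lem:blow} to these two sets, with $H=2R^{1/4}$ and with $A$ the projection of $B_{5R}$ onto the torus. A point of the torus has at most $C(1+R/L)^d\le CR^{2d\beta}$ lifts in $B_{5R}$. We obtain a translated configuration $\mu_0$ and a configuration $\mu_1\in\mathcal A$, both $b$-regular on $B_{5R}$, with
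\[
|\mu_0-\mu_1|(B_{5R})\le CR^{2d\beta+d/2+1/8}\le R^{d/2+1/7}.
\]
As potential for $\mu_0$ we take the translate of the normalized potential of the original configuration. Then $u=\phi_0-\phi_1$ satisfies $|u-\Delta_e\phi|\le2r$ on $B_{5R}$. In particular $|u|\le\Lambda R$ there, so Proposition \ref{prop:elliptic} applies.

Let $\Theta=\osc_{B_{10R}}\phi$. Since $R^{5/6}\le r$, we have obtained two inequalities that involve $\phi$ alone. For all $|e|,|e'|\le R$,
\begin{align}
\|\Delta_{e'}\Delta_e\phi\|_{2,R}&\le\Lambda\big(|e'|\Theta/R+r\big),\label{eq:second}\\
|\Delta_e\phi(0)|&\le CR^\gamma\big(\|\Delta_e\phi\|_{2,R}+r\big).\label{eq:first}
\end{align}
Now write $\Delta_{e'}\phi(x)=\Delta_{e'}\phi(x+e)-\Delta_{e'}\Delta_e\phi(x)$, for $x\in B_R$, and average over $e\in B_R$. The first term becomes the difference between the means of $\phi$ on two balls of radius $R$ whose centres are at distance $|e'|$. It is thus at most $C|e'|\Theta/R$ in absolute value. By \eqref{eq:second} and Minkowski's inequality,
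\[
\|\Delta_{e'}\phi\|_{2,R}\le\Lambda\big(|e'|\Theta/R+r\big).
\]
We insert this in \eqref{eq:first}, with $e'=e$. Since $C\Lambda\le R^\gamma$, we obtain \eqref{eq:lip}.
\end{proof}

\section{Moments of the displacement}\label{sec:moments}

We return to a general periodic plan $\pi$, coming from \eqref{eq:semi} or \eqref{eq:bip}, on the cube or on the torus. Periodic sets and functions are regarded as defined on the torus $\T$ of side $L$ or $2L$. In this section all radii $R$ are powers of two.

Let $\NN(z)$ be the least integer $s\ge s_0$ such that $\sD(z,R)\le s^p$ for all $R\in[C_1s,L]$. Let $\lambda_0^p=C\fe(\T)/|\T|$, with $C$ so large that $\sE(z,R)\le\lambda_0^p$ whenever $R\ge L/64$. We have, for every $q<\infty$,
\begin{equation}\label{eq:datamoments}
\EE\,\NN(z)^q+\EE\,\lambda_0^q\le C(d,p,q).
\end{equation}
For $\NN$, this follows by summing the bound of Lemma \ref{lem:data} over $R$. For $\lambda_0$, use the triangle inequality for $\WW_p$, Lemma \ref{lem:data} on $[0,L]^d$, and the trivial bound $\lambda_0\le CL$.

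Theorem \ref{thm:moments} reduces to the following deterministic estimate.

\begin{theo}\label{thm:cz}
For every $q\in[1,\infty)$ there is $C=C(d,p,q)$ such that
\[
\int_\T\ell^q\le C\int_\T\big(\lambda_0^q+\NN^q\big).
\]
\end{theo}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
The integral of $|x-y|^q$ against $\pi$ over one period is at most
\[
\frac1{|B_1|}\int_\T\ell(z)^q\rho(B_1(z))\,dz.
\]
We have $\EE\,\rho(B_1(z))^2\le C$. By the Cauchy--Schwarz inequality, Theorem \ref{thm:cz} with exponent $2q$, and \eqref{eq:datamoments}, the expectation of this integral is at most $C(d,p,q)\,n$. Undoing the dilation gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cz}]
Fix $K\ge C_1$ with $K^p\ge2^{d+2}C_0+1$. Let $\tau$ be chosen below, and let $\delta$ be given by Lemma \ref{lem:lin}. For $\lambda>0$ define
\[
\Omega_\lambda=\big\{z:\sE(z,R)>\lambda^p\text{ for some }R\ge\lambda/\delta\big\},\qquad\MM(z)=\sup\{\lambda:z\in\Omega_\lambda\}.
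\]
The sets $\Omega_\lambda$ decrease with $\lambda$, and $\MM\le\max(\lambda_0,L)$. We claim that
\begin{equation}\label{eq:goodlambda}
\big|\Omega_{K\lambda}\cap\{\NN\le\delta\lambda\}\big|\le C\tau|\Omega_\lambda|\qquad\text{for }\lambda\ge\lambda_0,
\end{equation}
with $C$ independent of $\tau$.

Let $z$ belong to the set on the left, and let $R_z$ be the largest radius with $\sE(z,R_z)>2^d\lambda^p$. Then $K\lambda/\delta\le R_z<L/64$. Every $z'\in B_{R_z}(z)$ satisfies $\sE(z',2R_z)>\lambda^p$, so $B_{R_z}(z)\subseteq\Omega_\lambda$. By Vitali's lemma, we can select among these balls a disjoint family $B_{R_j}(z_j)$ in $\T$ such that each $B_{R_z}(z)$ lies in some $B_{5R_j}(z_j)$.

By maximality, $\sE(z_j,64R_j)\le2^d\lambda^p$. Since $\NN(z_j)\le\delta\lambda$, we also have $\sD(z_j,64R_j)\le(\delta\lambda)^p$. Lemma \ref{lem:lin} therefore applies to $B_{64R_j}(z_j)$, with $2^{d/p}\lambda$ in place of $\lambda$. It provides a measure $\fr_j$ of mass at most $C\tau\lambda^p|B_{R_j}|$ such that
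\[
\fe\le2^dC_0\lambda^p(\rho+\mu)+\fr_j\qquad\text{on }B_{8R_j}(z_j).
\]

Consider a point $z$ as above with $B_{R_z}(z)\subseteq B_{5R_j}(z_j)$. There is $R\in[K\lambda/\delta,R_z]$ with $\sE(z,R)>(K\lambda)^p$. By \eqref{eq:kappa} and $\NN(z)\le\delta\lambda$, we have $(\rho+\mu)(B_R(z))\le4|B_R|$. The choice of $K$ then gives $\fr_j(B_R(z))>\lambda^p|B_R|$. By the weak type estimate for the maximal function of $\fr_j$, such points $z$ form a set of measure at most $C\tau|B_{R_j}|$. Summing over $j$ proves \eqref{eq:goodlambda}.

We multiply \eqref{eq:goodlambda} by $q\lambda^{q-1}$ and integrate, to find
\[
K^{-q}\int_\T\MM^q\le\lambda_0^q|\T|+C\tau\int_\T\MM^q+\delta^{-q}\int_\T\NN^q.
\]
Since $K$ does not depend on $\tau$, we can choose $\tau$ with $C\tau=K^{-q}/2$. As $\MM$ is bounded, the middle term can be absorbed. This gives the desired estimate with $\MM$ in place of $\ell$.

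Finally, fix $z$, let $\lambda=2\max(\MM(z),\NN(z)/\delta)$, and choose $R\in[\lambda/\delta,2\lambda/\delta)$. If $R\le L$, then $\sE(z,R)\le\lambda^p$ and $\sD(z,R)\le(\delta\lambda)^p$, so Lemma \ref{lem:lin}(1) gives $\ell(z)\le R$. If $R>L$, then $\ell(z)\le\sqrt dR$. In both cases $\ell\le C\delta^{-2}(\MM+\NN)$, which completes the proof.
\end{proof}

\end{document}
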